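\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\id{\operatorname{id}}
\def\Lip{\operatorname{Lip}}
\def\er{\mathbb R}
\def\D{\mathcal D}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\step#1#2{\par\medskip\noindent{\bf Step #1. #2.} }

\begin{document}

\title[Boundary values of Sobolev homeomorphisms]{Limits of planar homeomorphisms as boundary values of three-dimensional Sobolev homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

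\begin{abstract}
We determine the exponents $p\in[1,\infty)$ for which every homeomorphism of the two-sphere with a $W^{1,p}$ extension to the ball also has a homeomorphic $W^{1,p}$ extension. They are $p=1$ and $p>2$. The positive result holds for all monotone boundary maps and has a version for domains of arbitrary topology. In particular, every boundary homeomorphism extends to a $W^{1,1}$ homeomorphism, and boundary data in $W^{1,q}$, $q>1$, extend in the sharp class $W^{1,3q/2}$. This also gives a new characterization of the continuous limits of planar Sobolev homeomorphisms. The main tool is a quantitative form of Youngs' approximation theorem. A single example shows that the result fails for all $1<p\le2$.
\end{abstract}

\maketitle

\section{Introduction}

In a displacement problem of non-linear elasticity one minimizes a bulk energy among Sobolev homeomorphisms with given boundary values, or among their limits. The first thing to know is whether this class is non-empty. For a three-dimensional body the boundary datum is a map between surfaces, and we answer the question through the theory of limits of two-dimensional homeomorphisms. The basic notion of that theory is the following.

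\begin{definition}
A continuous map of one compact space onto another is \emph{monotone} if the preimage of every point is connected.
\end{definition}

Monotone maps have two classical characterizations, due to Youngs \cite{Y} and to Floyd and Fort \cite{FF}.

\begin{thm}\label{Classical}
For a continuous map $\phi$ of $\mathbb S^2$ onto itself the following are equivalent:
\begin{enumerate}[a)]
\item $\phi$ is monotone,
\item $\phi$ is a uniform limit of homeomorphisms,
\item $\phi$ has a continuous extension to the closed ball which maps the open ball homeomorphically onto itself.
\end{enumerate}
\end{thm}

The Sobolev counterpart of $a)\Leftrightarrow b)$ is well understood. Iwaniec and Onninen \cite{IO,IO2} identified the limits of planar $W^{1,q}$ homeomorphisms with the monotone Sobolev maps for $q\geq2$. For $q<2$ the limits were characterized by De Philippis and Pratelli \cite{DPP}, and Campbell \cite{C} showed that they are exactly the maps which are monotone up to a change on sets of small Hausdorff content. In this paper we prove the Sobolev counterpart of $a)\Leftrightarrow c)$.

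When $\phi$ is a homeomorphism this is the \emph{Sobolev homeomorphic extension problem}: if $\phi$ has a homeomorphic extension and also a $W^{1,p}$ extension, does it have an extension with both properties? For the planar disc the answer is positive for every $p$; see \cite{KO}, and \cite{KOX} for general Jordan targets. The three-dimensional problem was taken up by Hencl, Koski and Onninen \cite{HKO}. They gave a sufficient condition in terms of the \emph{lengths} of the images of dyadic grids, and deduced that a $W^{1,q}_{\rm loc}$ homeomorphism of $\er^2$ extends to a $W^{1,p}_{\rm loc}$ homeomorphism of $\er^3$ for $p<3q/2$. This does not reach the trace space $W^{1-1/p,p}$, whose elements may have infinite length on every line. Hencl and Koski \cite{HK} later showed by an example that the answer can be negative. The recent solution of the three-dimensional Ball--Evans problem \cite{OA} takes a Sobolev homeomorphism as its input, so it does not decide whether one exists.

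We work in the following setting.

\begin{definition}
A bounded domain $X\subset\er^3$ is \emph{regular} if $\overline X$ is bi-Lipschitz equivalent to a compact polyhedral $3$-manifold with boundary. If $X,Y$ are regular, a map $\phi:\partial X\to\partial Y$ is \emph{admissible} if it is the uniform limit of the boundary values of homeomorphisms of $\overline X$ onto $\overline Y$.
\end{definition}

Smooth domains and Lipschitz domains are regular. A boundary homeomorphism with a homeomorphic extension is admissible. For balls, the admissible maps are the monotone ones, by Theorem~\ref{Classical}. We write
\begin{equation}\label{defE}
\begin{gathered}
\omega(x,t)=\diam\phi\big(\partial X\cap \overline{B(x,t)}\big),\\
E_p(\phi)=\int_{\partial X}\int_0^1\Big(\frac{\omega(x,t)}{t}\Big)^p\,dt\,d\mathcal H^2(x).
\end{gathered}
\end{equation}
The extension theorem is as follows.

\begin{thmx}\label{MainTheorem}
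Let $X,Y\subset\er^3$ be regular domains and let $\phi:\partial X\to\partial Y$ be admissible. There is a continuous $h:\overline X\to\overline Y$, equal to $\phi$ on $\partial X$, which is a locally bi-Lipschitz homeomorphism of $X$ onto $Y$ and has all of the following properties:
\begin{enumerate}[a)]
\item $h\in W^{1,1}(X,\er^3)$,
\item if $1<p<\infty$ and $E_p(\phi)<\infty$, then $h\in W^{1,p}(X,\er^3)$,
\item if $2<p<\infty$, then $h\in W^{1,p}(X,\er^3)$ if and only if $\phi\in W^{1-1/p,p}(\partial X,\er^3)$,
\item if $1<q<\infty$ and $\phi\in W^{1,q}(\partial X,\er^3)$, then $h\in W^{1,3q/2}(X,\er^3)$,
\item if $0<\alpha\le1$ and $\phi\in C^{0,\alpha}(\partial X,\er^3)$, then $h\in C^{0,\alpha}(\overline X,\er^3)$.
\end{enumerate}
If $\phi$ is a homeomorphism, then $h$ is a homeomorphism of $\overline X$ onto $\overline Y$.
\end{thmx}

The restriction $p>2$ in $c)$ is necessary.

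\begin{thmx}\label{Counterexample}
There is a homeomorphism of $\mathbb S^2$ which has a $W^{1,2}$ extension to the ball, but has no homeomorphic extension of class $W^{1,p}$ for any $p>1$.
\end{thmx}

Thus, for $1\le p<\infty$, \emph{the Sobolev homeomorphic extension problem for the three-dimensional ball has a positive answer if and only if $p=1$ or $p>2$.}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Part $b)$ replaces the lengths in the criterion of \cite{HKO} by diameters. Part $d)$ reaches the endpoint $3q/2$, which cannot be exceeded \cite{HKO}.
\item The main result is Theorem~\ref{MainTheorem}. We claim no priority for the existence of counterexamples, which we attribute to \cite{HK}. We prove Theorem~\ref{Counterexample} in full because we need the exact range of exponents, including $p=2$. No proof below depends on \cite{HK} or \cite{HKO}.
\item We obtain no bound on $h^{-1}$ and no lower bound on the Jacobian. For $1<p\le2$ we give the sufficient condition $b)$, but not a characterization of the traces of homeomorphisms.
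\end{enumerate}
\end{remarks}

As a first application we add a characterization of limits of planar homeomorphisms to those in \cite{C,DPP,IO2}. Let $\mathcal Q=(-1,1)^2$, and regard $\overline{\mathcal Q}$ as the bottom face of the cube $K=\overline{\mathcal Q}\times[0,2]$. We write $W^{1,q}_{\id}(\mathcal Q,\er^2)=\id+W^{1,q}_0(\mathcal Q,\er^2)$. Recall that limits of homeomorphisms in this space are automatically continuous when $q\ge2$.

\begin{corollary}
Let $1<q<\infty$ and let $u\in W^{1,q}_{\id}(\mathcal Q,\er^2)$ be continuous on $\overline{\mathcal Q}$. Then $u$ is a limit of homeomorphisms in $W^{1,q}_{\id}(\mathcal Q,\er^2)$ if and only if there is a continuous $h:K\to K$ of class $W^{1,3q/2}$ which maps the interior of $K$ homeomorphically onto itself, equals $u$ on the bottom face, and is the identity on the other faces.
\end{corollary}

\begin{proof}
Let $\phi$ be $u$ on the bottom face and the identity on the others. If $u$ is a limit of homeomorphisms, then it is a uniform limit of homeomorphisms fixing $\partial\mathcal Q$, by \cite[Theorem~A(ii)]{DPP}. Hence $\phi$ is admissible and Theorem~\ref{MainTheorem}$\,d)$ applies. Conversely, if $h$ exists then $\phi$ is monotone by Theorem~\ref{Classical}, and so is $u$. Monotone maps in $W^{1,q}_{\id}$ are strong limits of diffeomorphisms by \cite{IO}; see \cite[Theorem~1.1(ii)]{DPP}.
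\end{proof}

\subsection{Plan for the paper and outline of the proof of Theorem~\ref{MainTheorem}}

Section~\ref{Preliminaries} contains the notation, the estimates of $E_p(\phi)$, and the topological results we quote.

In Section~\ref{Youngs} we prove a quantitative version of Youngs' theorem. Given $\sigma>0$, let $\rho(x)$ be the radius at which the oscillation of $\phi$ near $x$ reaches a small multiple of $\sigma$. We find a homeomorphism within distance $C\sigma$ of $\phi$ whose derivative is at most $C\sigma/\rho(x)$. To do so we take an arrival grid of size $\sigma$ in the target, as in \cite{C,DPP}. Instead of following the image of a grid from the preimage, which may be very long, we copy the arrival grid into a mesh of local size $\rho$ in the preimage.

This construction is local in the target. We can therefore pass from $\sigma$ to $\sigma/2$ in a bounded number of stages, each of which alters the map only over disjoint small discs. Such an alteration can be made at a cost independent of its complexity, by shrinking the discs first.

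In Section~\ref{Extension} we stack the resulting isotopies. The graph of $\rho$ is sent to height $\sigma$, so the extension does not preserve the distance from the boundary. The use of the oscillation as a height, and of boundedly many families of disjoint discs, goes back to the quasiconformal extensions of Beurling and Ahlfors \cite{BA} and of Tukia and V\"ais\"al\"a \cite{TV}.

Theorem~\ref{Counterexample} is proved in Section~\ref{Examples}.

\section{Preliminaries}\label{Preliminaries}

Throughout, $\sigma_j=2^{-j}$ and PL means finitely piecewise linear. From now on balls and neighborhoods of a given radius are closed.

\subsection{Square complexes}
Take a closed triangulated surface and cut each triangle into three quadrilaterals by joining its barycenter to the midpoints of its sides. Identify each quadrilateral with the unit square by a PL map which is affine on the sides. We call the result, with its path metric, a \emph{square complex}. It is PL and bi-Lipschitz equivalent to the original surface. Each vertex belongs to at least three squares, and the complex is covered by finitely many bi-Lipschitz charts. A \emph{dyadic square} is a closed dyadic subsquare $Q$ of one of the unit squares, and $\ell(Q)$ is its side length.

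In Sections~\ref{Preliminaries} and~\ref{Youngs}, $M$ and $N$ are connected square complexes and $\phi:M\to N$ is a uniform limit of homeomorphisms. Then $\phi$ is monotone, so the preimage of every non-empty compact connected set is non-empty and connected. Unless stated otherwise, constants depend only on $M$ and $N$.

\subsection{The oscillation of the boundary map}
We define $\omega$ and $E_p(\phi)$ as in \eqref{defE}, using the metrics of $M$ and $N$. The finiteness of $E_p(\phi)$ depends only on small values of $t$ and is invariant under bi-Lipschitz changes of the metrics. For $a>0$ put
$$
\rho(x,a)=\sup\{t\in(0,1]:\ \omega(x,t)\le a\}.
$$
The function $\rho(\cdot,a)$ has a positive lower bound, by uniform continuity. It is $1$-Lipschitz, because $B(x',t-\dist(x,x'))\subset B(x,t)$.

\begin{lemma}\label{Sum}
Let $a\in(0,1]$ and $1\le p<\infty$. The sum
$$
\sum_{j\geq0}\sigma_j^p\int_M\rho(x,a\sigma_j)^{1-p}\,dx
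$$
is finite if $p=1$, and is at most $C(a,p)(1+E_p(\phi))$ if $p>1$.
\end{lemma}

\begin{proof}
The case $p=1$ is immediate. For $p>1$ write $\rho^{1-p}=1+(p-1)\int_\rho^1t^{-p}\,dt$. If $\rho(x,a\sigma_j)<t\le1$ then $\sigma_j<\omega(x,t)/a$, and the sum of $\sigma_j^p$ over such $j$ is at most $2(\omega(x,t)/a)^p$.
\end{proof}

\begin{lemma}\label{Trace}
If $p>2$ and $\phi\in W^{1-1/p,p}$, then $E_p(\phi)<\infty$. If $q>1$ and $\phi\in W^{1,q}$, then $E_{3q/2}(\phi)<\infty$.
\end{lemma}

\begin{proof}
Both claims are local, so we work in charts of $M$ and $N$ and with small $t$. A planar homeomorphism maps a disc into the convex hull of the image of its boundary. Passing to the limit gives
\begin{equation}\label{MaxPrinciple}
\omega(x,t)\le\diam\phi(\partial B(x,r))\qquad\text{for }t\le r\le2t.
\end{equation}

Let $p>2$. After multiplication by a cut-off function, $\phi$ is the restriction to $\er^2\times\{0\}$ of a map $U\in W^{1,p}(\er^3,\er^2)$. Since $\phi$ is continuous, the usual extension by mollification gives a continuous $U$. Fix $b\in(2,p)$. For almost every $r$, Morrey's inequality on the two-dimensional sphere $S_r$ with center $(x,0)$ and radius $r$ gives
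$$
\big(\diam U(S_r)\big)^b\le Cr^{b-2}\int_{S_r}|DU|^b\,d\mathcal H^2 .
$$
Average over $r\in(t,2t)$ and use \eqref{MaxPrinciple}. All these spheres lie in the ball with center $(x,t)$ and radius $3t$, so
$$
\big(\omega(x,t)/t\big)^b\le C\,\mathcal M(|DU|^b)(x,t),
$$
where $\mathcal M$ is the maximal operator in $\er^3$. The first claim follows, since $\mathcal M$ is bounded on $L^{p/b}$.

For the second claim let $g=|D\phi|$ on the chart and $g=0$ elsewhere. By \eqref{MaxPrinciple} and averaging over circles,
$$
\frac{\omega(x,t)}t\le\frac C{t^2}\int_{B(x,2t)}g\le C\min\big\{\mathcal Mg(x),\,t^{-2/q}\|g\|_q\big\},
$$
now with the planar maximal operator. The integral over $t\in(0,\infty)$ of the power $3q/2$ of this minimum is $C\|g\|_q^{q/2}(\mathcal Mg(x))^q$, which is integrable in $x$.
\end{proof}

\subsection{Extension results}
The first result we quote is Tutte's embedding theorem \cite{T}, in the form given by Floater \cite[Theorem~4.1]{F}.

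\begin{thm}\label{Tutte}
Let $D$ be a triangulated closed disc in which no interior edge has both endpoints on $\partial D$. Let $\beta$ be a homeomorphism of $\partial D$ onto the boundary of a convex polygon $P$ which is affine on each boundary edge. There is a unique extension of $\beta$ which is affine on each triangle and sends each interior vertex to the average of the images of its neighbors. This extension is a homeomorphism of $D$ onto $P$.
\end{thm}

The condition on edges holds after one barycentric subdivision. We also use two standard facts of low-dimensional topology; see \cite{E} for the first and \cite{M,Ha} for the second.

\begin{thm}\label{Moise}
Sufficiently close homeomorphisms between closed surfaces are isotopic. If a PL homeomorphism between the boundaries of two compact PL $3$-manifolds extends to a homeomorphism of the manifolds, then it extends to a PL homeomorphism.
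\end{thm}

\section{A quantitative Youngs theorem}\label{Youngs}

The following theorem is the main step and may be of independent interest.

\begin{thm}\label{Isotopy}
There are $j_0\in\mathbb N$, $\epsilon\in(0,1)$ and $C$, depending only on $M$ and $N$, with the following property. Put $r_j(x)=\rho(x,\epsilon\sigma_j/2)$. For $j\geq j_0$ there are PL homeomorphisms $v_j:M\to N$ and maps $V_j:M\times[0,1]\to N$ such that
\begin{enumerate}[a)]
\item $V_j(\cdot,0)=v_{j+1}$, $V_j(\cdot,1)=v_j$, and $(x,\tau)\mapsto(V_j(x,\tau),\tau)$ is a bi-Lipschitz homeomorphism of $M\times[0,1]$ onto $N\times[0,1]$,
\item $\dist(V_j(x,\tau),\phi(x))\le C\sigma_j$ and $|\partial_\tau V_j|\le C\sigma_j$,
\item $|D_xV_j(x,\tau)|\le C\sigma_j/r_j(x)$ for every $\tau$ and almost every $x$.
\end{enumerate}
\end{thm}

No bound is claimed for the bi-Lipschitz constant in $a)$.

We start with the approximating homeomorphisms. A \emph{$j$-partition} of $N$ is obtained from the dyadic squares of side $\sigma_j$ by splitting some of them, possibly none or all, into four.

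\begin{lemma}\label{Approximation}
There are $j_0$, $\epsilon$, $C$ and $C_0$ such that to each $j$-partition $\D$ with $j\geq j_0$ one can assign a PL homeomorphism $v_\D:M\to N$ with the following properties:
\begin{enumerate}[a)]
\item $\dist(v_\D(x),\phi(x))\le C\sigma_j$ for all $x$,
\item $|Dv_\D(x)|\le C\sigma_j/r_j(x)$ for almost all $x$,
\item if the same squares of two $j$-partitions $\D$ and $\D'$ meet $B(y,C_0\sigma_j)$, then $v_\D^{-1}(y)=v_{\D'}^{-1}(y)$.
\end{enumerate}
If $\D$ is both a $j$-partition and a $(j+1)$-partition, the assigned map is the same in both roles.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_j$. For $y\in N$ let $s(y)\in\{\sigma/2,\sigma\}$ be the smallest side length of a square of $\D$ containing $y$. The construction refers only to $\D$ and $s$, and $\sigma$ appears only in the estimates. This gives the last sentence of the lemma.

\step{1}{A trivalent arrival grid}
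Every corner $z$ of a square of $\D$ belongs to at least three squares. If it belongs to four or more, cut off from each of them the right isosceles triangle with apex $z$ and legs $s(z)/4$, and unite these triangles into a new polygon. We call the new polygons and the truncated squares \emph{tiles}. A truncated square is a convex polygon. We identify a new polygon with the regular polygon having the same sides, by a map which is affine on each of its triangles. The boundaries of the tiles form a graph $G$ with straight edges in which every vertex has degree three.

Up to scaling by $\sigma$ there are only finitely many local configurations. We can therefore fix $j_0$, then a small $\delta>0$, and then $\epsilon\in(0,\delta/4)$, so that the following statements hold. Here $A^+$ denotes the $3\delta\sigma$-neighborhood of $A$, and $B_z=B(z,\delta s(z))$.
\begin{enumerate}[(G1)]
\item If each of $A_1,A_2$ is a vertex or a closed edge of $G$ and $A_1\cap A_2=\emptyset$, then $A_1^+\cap A_2^+=\emptyset$.
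\item For each tile $P$ the set $P^+$ is a closed disc. If an edge $e=zz'$ is not contained in $P$, then every path in $e^+$ from $\{z\}^+$ to $\{z'\}^+$ has a point outside $P^+$.
\item If two different edges have a common endpoint $z$, then their $\epsilon\sigma$-neighborhoods meet only inside $B_z$.
\end{enumerate}

\step{2}{A mesh in the preimage}
For a dyadic square $Q\subset M$ let $Q^*$ be its $3\ell(Q)$-neighborhood. Call $Q$ \emph{fine} if
$$
\diam\phi(Q^*)\le\epsilon\min_{\phi(Q^*)}s .
$$
All sufficiently small squares are fine, and so are the children of a fine square. Hence the maximal fine squares form a finite partition of $M$.

The sides of two touching maximal fine squares $Q,Q'$ differ by a factor of at most two. Indeed, if $\ell(Q')\le\ell(Q)/4$, then the parent $\hat Q'$ of $Q'$ satisfies $(\hat Q')^*\subset Q^*$ and so is fine, which is impossible. Join the center of each maximal fine square $Q$ to all corners of such squares lying on $\partial Q$. This gives a triangulation $\mathcal T$ of $M$ by right isosceles triangles, and
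\begin{equation}\label{SmallImages}
\diam\phi(T)\le\epsilon\sigma\qquad\text{for all }T\in\mathcal T .
\end{equation}
Moreover, for every maximal fine square $Q$,
\begin{equation}\label{MeshSize}
r_j(x)\le9\ell(Q)\qquad\text{for all }x\in Q.
\end{equation}
This is trivial if $9\ell(Q)\ge1$. Otherwise the parent $\hat Q$ is not fine and $\hat Q^*\subset B(x,9\ell(Q))$, so $\omega(x,9\ell(Q))>\epsilon\sigma/2$.

\step{3}{Copying the arrival grid into the mesh}
For a non-empty compact connected $A\subset N$, let $\Gamma(A)$ be the union of the boundaries of all triangles $T\in\mathcal T$ with $\phi(T)\cap A\ne\emptyset$. Since $\phi^{-1}(A)$ is connected, $\Gamma(A)$ is a connected graph. By \eqref{SmallImages} its image lies in the $\epsilon\sigma$-neighborhood of $A$.

For a vertex $z$ of $G$ put $K_z=\Gamma(B_z)$. These graphs are pairwise disjoint by (G1). For an edge $e=zz'$ the graph $\Gamma(e)$ meets both $K_z$ and $K_{z'}$. Let $\gamma_e$ be a path in $\Gamma(e)$ from $K_z$ to $K_{z'}$ with the least number of edges. It meets $K_z\cup K_{z'}$ only at its endpoints, and by (G1) it meets no other $K_w$.

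The set $\phi(\gamma_e)$ does not meet $B_z$. Otherwise an edge of $\gamma_e$ would lie on a triangle whose image meets $B_z$, and this edge would belong to $K_z$. The same holds for $B_{z'}$. By (G1) and (G3), the paths $\gamma_e$ are therefore pairwise disjoint.

Each $K_z$ thus contains three distinct endpoints of such paths. Choose a minimal connected subgraph of $K_z$ containing them. It is the union of three paths, one of them possibly trivial, which start at a vertex $\hat z$, end at these endpoints, and are otherwise disjoint. Prolong each $\gamma_e$ by the corresponding paths to a simple path $\hat\gamma_e$ from $\hat z$ to $\hat z'$. Different paths $\hat\gamma_e$ meet only at common endpoints. Their union $\hat G$ is therefore a subdivision of $G$ contained in the edges of $\mathcal T$.

Define a homeomorphism $\beta:\hat G\to G$ by sending $\hat z$ to $z$ and mapping the edges of $\hat\gamma_e$ affinely onto consecutive equal parts of $e$. By construction, $\phi(\hat z)$ is within $2\delta\sigma$ of $z$, and $\phi(\hat\gamma_e)$ lies in the $2\delta\sigma$-neighborhood of $e$.

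\step{4}{Filling the faces}
Take a homeomorphism $f:M\to N$ with $\dist(f,\phi)<\delta\sigma$. For a tile $P$, the Jordan curve $f(\beta^{-1}(\partial P))$ lies in the disc $P^+$, so it bounds a closed disc in $P^+$. Let $D_P$ be the preimage of this disc under $f$.

If an edge $e$ is not contained in $P$, then $\hat\gamma_e$ has a point outside $D_P$ by (G2). It can meet $\partial D_P$ only at its endpoints, so it misses the interior of $D_P$. Thus the interior of $D_P$ is a component of $M\setminus\hat G$, namely the one with boundary $\beta^{-1}(\partial P)$. In particular $D_P$ does not depend on $f$, it is a union of triangles of $\mathcal T$, and different discs $D_P$ have disjoint interiors.

Apply Theorem~\ref{Tutte} to the barycentric subdivision of $D_P$ to extend $\beta$ to a PL homeomorphism of $D_P$ onto $P$. The inverses of these maps fit together into a continuous injection of $N$ into $M$, which is onto by invariance of domain. Its inverse is $v_\D$.

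Property $a)$ follows from $f(D_P)\subset P^+$. Let $Q$ be a maximal fine square. Each triangle of the subdivision contained in $Q$ has altitudes comparable to $\ell(Q)$, and is mapped affinely into a convex polygon of diameter at most $C\sigma$. Hence $|Dv_\D|\le C\sigma/\ell(Q)$ on $Q$, and \eqref{MeshSize} gives $b)$.

\step{5}{Locality}
The only choices were those of the paths $\gamma_e$ and of the minimal subgraphs in Step~3. Only countably many finite graphs can occur. We enumerate them once and for all, and always choose the first possible one.

A square $Q$ with $\diam\phi(Q^*)>\epsilon\sigma$ is not fine for any $j$-partition. For any other square, fineness depends only on the values of $s$ on $\phi(Q^*)$. A square is maximal fine exactly when it is fine and has no fine parent. Consequently, the triangles of $\mathcal T$ whose images meet a set $A$ are determined by $\D$ in a $C\sigma$-neighborhood of $A$.

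It follows in turn that $K_z$, $\gamma_e$, $\hat\gamma_e$, and the triangulated disc $D_P$ with its map onto $P$ are determined by $\D$ in a $C\sigma$-neighborhood of $z$, $e$, $e$ and $P$ respectively. This is $c)$.
\end{proof}

The next lemma combines the Alexander trick with a shrinking of the target. By a \emph{chart disc} $B$ of radius $r$ we mean a round disc in one of the fixed charts of $N$ whose concentric double $2B$ lies in the same chart.

\begin{lemma}\label{Shrinking}
Let $v,v':M\to N$ be bi-Lipschitz homeomorphisms. Suppose that $v'\circ v^{-1}$ is the identity outside a union of chart discs $B_i$ of radius $r$ whose doubles are pairwise disjoint. Then there is an isotopy $V$ from $v$ to $v'$ such that $(x,\tau)\mapsto(V(x,\tau),\tau)$ is bi-Lipschitz and
$$
\begin{gathered}
\dist(V,v)\le Cr,\qquad|\partial_\tau V|\le Cr,\\
|D_xV|\le C(|Dv|+|Dv'|+r).
\end{gathered}
$$
\end{lemma}

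\begin{proof}
The map $k=v'\circ v^{-1}$ sends each $B_i$ onto itself. Use coordinates centered at the center of $B_i$. For $\tau\in[0,1]$ let $k_\tau(y)=\tau k(y/\tau)$ on $\tau B_i$, and let $k_\tau$ be the identity elsewhere. Then $k_0=\id$ and $k_1=k$. The map $(y,\tau)\mapsto(k_\tau(y),\tau)$ is bi-Lipschitz, with a constant depending on $k$.

For $\lambda\in(0,1]$ let $R_\lambda$ be the radial homeomorphism which equals $y\mapsto\lambda y$ on each $B_i$, is affine along the radii of $2B_i\setminus B_i$, and is the identity outside the discs $2B_i$. Then $|DR_\lambda|\le C$ and $|\partial_\lambda R_\lambda|\le Cr$, uniformly in $\lambda$.

Fix $\lambda_0>0$ and run through the following three isotopies:
$$
\begin{aligned}
&R_\lambda\circ v,&&\text{$\lambda$ from $1$ to $\lambda_0$},\\
&R_{\lambda_0}\circ k_\tau\circ v,&&\text{$\tau$ from $0$ to $1$},\\
&R_\lambda\circ v',&&\text{$\lambda$ from $\lambda_0$ to $1$}.
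\end{aligned}
$$
The first and the third satisfy the estimates for every $\lambda_0$. The second equals $R_{\lambda_0}\circ v$ outside the sets $v^{-1}(B_i)$. On these sets all of its first derivatives are bounded by $\lambda_0C(k,v)$, which is less than $r$ if $\lambda_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Isotopy}]
Let $v_j$ be the map assigned by Lemma~\ref{Approximation} to the partition into squares of side $\sigma_j$. After increasing $j_0$, the $C_0\sigma_j$-neighborhood of each such square lies in a chart disc of radius $C_1\sigma_j$. The double of each of these discs meets only boundedly many other doubles. So we can color the squares with $m$ colors, $m$ independent of $j$, in such a way that the doubled discs of each color are pairwise disjoint.

Let $\D_i$ be the $j$-partition in which exactly the squares of colors $1,\dots,i$ are split. Then $v_{\D_0}=v_j$ and $v_{\D_m}=v_{j+1}$. By Lemma~\ref{Approximation}$\,c)$, the maps $v_{\D_i}$ and $v_{\D_{i-1}}$ satisfy the hypothesis of Lemma~\ref{Shrinking} with $r=C_1\sigma_j$. Concatenate the $m$ resulting isotopies. The estimates follow from Lemma~\ref{Approximation}$\,a)$ and $b)$, since $r_j\le1$.
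\end{proof}

\section{Proof of the extension theorem}\label{Extension}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
The statement is bi-Lipschitz invariant, so we may assume that $\overline X$ and $\overline Y$ are polyhedral. Identify their boundaries with square complexes $M$ and $N$, and fix PL collars $M\times[0,1]\subset\overline X$ and $N\times[0,1]\subset\overline Y$ in which the boundaries correspond to the level $0$. The map $\phi$ induces a bijection between the components of $M$ and those of $N$. We apply Theorem~\ref{Isotopy} to each pair of components, with a common large $j_0$.

\step{1}{The layers}
For $j\geq j_0$ define
$$
t_j(x)=\min_{j_0\le i\le j}2^{i-j-1}r_i(x).
$$
These functions are positive and $1$-Lipschitz, with $t_j\le r_j/2\le1/2$ and $t_{j+1}\le t_j/2$. Bounding the maximum of the terms $(2^{i-j-1}r_i)^{1-p}$ by their sum, we get for $p\geq1$
\begin{equation}\label{Layers}
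\begin{aligned}
\sum_{j\geq j_0}\sigma_j^pt_j^{1-p}
&\le2^{p-1}\sum_{i\geq j_0}\sigma_i^pr_i^{1-p}\sum_{j\geq i}2^{-(j-i)p}\,2^{(j-i)(p-1)}\\
&=2^p\sum_{i\geq j_0}\sigma_i^pr_i^{1-p}.
\end{aligned}
\end{equation}
Divide the layer $L_j=\{t_{j+1}(x)\le t\le t_j(x)\}$ into a lower part $L_j^-$, where $t\le\frac32t_{j+1}(x)$, and the remaining upper part $L_j^+$. Define $\lambda:L_j\to[0,2]$ by
$$
\lambda(x,t)=
\begin{cases}
2\big(t/t_{j+1}(x)-1\big)&\text{on }L_j^-,\\[1mm]
1+\dfrac{t-\frac32t_{j+1}(x)}{t_j(x)-\frac32t_{j+1}(x)}&\text{on }L_j^+.
\end{cases}
$$
The map $(x,t)\mapsto(x,\lambda)$ is a bi-Lipschitz homeomorphism of $L_j$ onto $M\times[0,2]$. Since $t_j-\frac32t_{j+1}\geq t_j/4$, we have $|\nabla\lambda|\le C/t_{j+1}(x)$ on $L_j^-$ and $|\nabla\lambda|\le C/t_j(x)$ on $L_j^+$.

\step{2}{The extension in the collar}
On $L_j$ put
$$
h(x,t)=\Big(V_j\big(x,\min\{\lambda,1\}\big),\ \sigma_{j+1}\big(1+\tfrac12\lambda\big)\Big),\qquad\lambda=\lambda(x,t).
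$$
By Theorem~\ref{Isotopy}$\,a)$ this is a bi-Lipschitz homeomorphism of $L_j$ onto $N\times[\sigma_{j+1},\sigma_j]$. The definitions on neighboring layers agree, because $h(x,t_j(x))=(v_j(x),\sigma_j)$. So $h$ is a locally bi-Lipschitz homeomorphism of $\{0<t\le t_{j_0}(x)\}$ onto $N\times(0,\sigma_{j_0}]$.

For $0<t\le t_j(x)$ the point $h(x,t)$ is within $C\sigma_j$ of $(\phi(x),0)$. Each $t_j$ has a positive minimum, so $h$ extends continuously to the boundary with the values $\phi$.

\step{3}{The extension in the rest of the domain}
Choose a homeomorphism $f:M\to N$ close to $\phi$ which extends to a homeomorphism of $\overline X$ onto $\overline Y$. As $j_0$ is large, $v_{j_0}$ is close to $f$ and so isotopic to it. Using the collar, we see that $v_{j_0}$ also extends to a homeomorphism, and hence to a PL homeomorphism $H:\overline X\to\overline Y$ by Theorem~\ref{Moise}. For balls one can simply take the cone over $v_{j_0}$.

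Stretching the collars in the variable $t$ gives bi-Lipschitz identifications of $\overline X\setminus\{t<t_{j_0}(x)\}$ with $\overline X$ and of $\overline Y\setminus(N\times[0,\sigma_{j_0}))$ with $\overline Y$. With these identifications we let $h=H$ on the remaining part of $X$. Then $h$ is continuous on $\overline X$ and is a locally bi-Lipschitz homeomorphism of $X$ onto $Y$. If $\phi$ is injective, $h$ is a continuous bijection between compact sets, and so a homeomorphism.

\step{4}{The estimates}
Theorem~\ref{Isotopy} and Step~1 give
\begin{equation}\label{Gradient}
|Dh|\le\frac{C\sigma_j}{t_{j+1}(x)}\quad\text{on }L_j^-,\qquad
|Dh|\le\frac{C\sigma_j}{t_j(x)}\quad\text{on }L_j^+.
\end{equation}
Over the point $x$ these two sets have thickness at most $t_{j+1}(x)$ and $t_j(x)$ respectively. Therefore, by \eqref{Layers},
$$
\sum_{j\geq j_0}\int_{L_j}|Dh|^p\le C(p)\sum_{j\geq j_0}\sigma_j^p\int_Mr_j(x)^{1-p}\,dx .
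$$
Outside the layers $h$ is Lipschitz. So $a)$ and $b)$ follow from Lemma~\ref{Sum}. Parts $c)$ and $d)$ follow from $b)$ and Lemma~\ref{Trace}, the necessity in $c)$ being the trace theorem.

Finally, let $\phi\in C^{0,\alpha}$. Then $r_j\geq c\sigma_j^{1/\alpha}$, with $c>0$ depending on $\phi$. Since $1/\alpha\geq1$, also $t_j\geq\frac c2\sigma_j^{1/\alpha}$. Now \eqref{Gradient} yields $|Dh(x,t)|\le C(\phi)t^{\alpha-1}$ in the collar, which implies $e)$.
\end{proof}

\section{An example for $1<p\le2$}\label{Examples}

The example twists the plane around a long serpentine strip whose image is very thin. The thinness makes the twist cheap in $H^{1/2}=W^{1/2,2}$. In a homeomorphic extension, on the other hand, the twist forces the images of many segments to visit every part of the serpentine.

We write $[\,\cdot\,]$ for the homogeneous $H^{1/2}(\er)$ seminorm, which is invariant under dilations, and $\mathbb T=\er/2\pi\mathbb Z$.

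\begin{lemma}\label{CheapTwist}
Let $g:[-1,1]\to\er^2$ be smooth and let $\kappa>0$. There are increasing homeomorphisms $\psi_\theta$ of $[0,1]$, $\theta\in\mathbb T$, such that $(\theta,s)\mapsto(\theta,\psi_\theta(s))$ is bi-Lipschitz and the function
$$
F(\theta,s)=g\big(\cos(\theta+2\pi\psi_\theta(s))\big)-g(\cos\theta),
$$
extended by zero for $s\notin[0,1]$, satisfies $\int_{\mathbb T}[F(\theta,\cdot)]^2\,d\theta<\kappa$.
\end{lemma}

\begin{proof}
First fix $\theta$, and let $b(z)=g(\cos(\theta+2\pi z))-g(\cos\theta)$. By the symmetries of the cosine, $[0,1]$ splits into at most two intervals $[z_0-a,z_0+a]$ on each of which $b(z_0+az)=\tilde b(1-|z|)$, where $\tilde b$ is Lipschitz and $\tilde b(0)=0$.

There are even Lipschitz functions $\chi$, non-increasing in $|z|$, with $\chi(0)=1$, $\chi=0$ for $|z|\geq1$, and $[\chi]$ arbitrarily small. One may take the traces of the logarithmic cut-off functions in the plane. On each of the intervals put
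$$
\psi(z_0+az)=z_0+a\operatorname{sgn}(z)(1-\chi(z)).
$$
Then $b(\psi(z_0+az))=\tilde b(\chi(z))$, so $[b\circ\psi]\le C(g)[\chi]$ is as small as we wish. The function $\psi$ is Lipschitz and non-decreasing. Replacing it by $(1-\mu)\psi+\mu\id$ with small $\mu>0$ makes it bi-Lipschitz and changes $b\circ\psi$ only slightly in the Lipschitz norm.

By continuity the same $\psi$ works for all nearby $\theta$. Hence $\mathbb T$ can be divided into finitely many arcs, on each of which a fixed bi-Lipschitz $\psi$ gives $[F(\theta,\cdot)]^2<\kappa/4\pi$. In short intervals around the endpoints of the arcs, interpolate linearly in $\theta$ between the two neighboring functions $\psi$. There $[F(\theta,\cdot)]$ is bounded independently of the lengths of these intervals, so their contribution can be made smaller than $\kappa/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Counterexample}]
By bi-Lipschitz invariance we may replace the ball by the cube $K=\overline{\mathcal Q}\times[0,2]$. For large $n$ choose pairwise disjoint closed squares $S_n\subset\mathcal Q$ of side $2^{-n}$ which converge to a point of $\mathcal Q$. We construct homeomorphisms $\phi_n$ supported in $S_n$. We then let $\phi=\phi_n$ on $S_n$, and $\phi=\id$ on the rest of $\partial K$. This is a homeomorphism of $\partial K$. For fixed $n$ write
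$$
\sigma=2^{-n},\qquad\lambda=\sigma^5,\qquad\ell=\lambda^n.
$$

\step{1}{The serpentine and its compression}
Let $\Lambda:[0,L]\to S_n$ be a smooth arc, parametrized by length, which runs back and forth along horizontal segments of length $\sigma/2$. The segments are at distance $10\ell$ from one another, are joined by turns of curvature at most $1/(4\ell)$, and fill the central square of side $\sigma/2$.

We use normal coordinates $(\xi,\zeta)\in[0,L]\times[-2\ell,2\ell]$ around $\Lambda$. They are locally bi-Lipschitz with an absolute constant. The part $L/4\le\xi\le3L/4$ of the arc contains all the segments crossing the central square $S_n'$ of side $\sigma/5$. The set
$$
Z=\{L/4\le\xi\le3L/4,\ |\zeta|<\ell/2\}
$$
has area at least $c\sigma^2$.

Let $\chi_1(\xi)$ equal $1$ on $[\ell,L-\ell]$ and decrease linearly to $0$ at the ends of $[0,L]$. Let $\chi_2(\zeta)$ equal $\zeta$ on $[-\ell,\ell]$ and go linearly to $0$ at $\pm2\ell$. For $a\in[0,1)$ define
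$$
u_a(\xi,\zeta)=\big(\xi,\ \zeta-(1-a)\chi_1(\xi)\chi_2(\zeta)\big),
$$
and let $u_a$ be the identity outside the strip. These maps are Lipschitz with an absolute constant and move points by at most $\ell$. For $a>0$ they are homeomorphisms, and $u_a\to u_0$ in the Lipschitz norm as $a\to0$. By interpolation between $L^2$ and $H^1$,
\begin{equation}\label{Compression}
\|u_0-\id\|_{H^{1/2}(\er^2)}\le C\sigma^{3/2}.
\end{equation}

\step{2}{The twist}
Put $A=L/2-\ell$ and $g(z)=\Lambda(L/2+Az)$. For small $w>0$ consider the thin elliptic annulus
$$
\xi=L/2+A(1-ws)\cos\theta,\qquad\zeta=\ell(1-ws)\sin\theta,\qquad(\theta,s)\in\mathbb T\times[0,1].
$$
It surrounds $Z$, and on it $u_0=g((1-ws)\cos\theta)$. With $\psi_\theta$ from Lemma~\ref{CheapTwist}, let
$$
T(\theta,s)=\big(\theta+2\pi\psi_\theta(s),\ \psi_\theta(s)\big)
$$
on the annulus and $T=\id$ elsewhere. This is a bi-Lipschitz Dehn twist.

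In the coordinates $(\theta,s)$ the difference $u_0\circ T-u_0$ is a function $F_w$ which vanishes for $s\notin(0,1)$. As $w\to0$ it tends to $F$ in the Lipschitz norm. The coordinates $(\theta,ws)$ do not depend on $w$. In these coordinates the $H^{1/2}$ norm is controlled by the $L^2$ norm and the seminorms in the two separate variables, as one sees by the Fourier transform. Hence
$$
\|u_0\circ T-u_0\|_{H^{1/2}(\er^2)}^2\le C(n)\Big(\int_{\mathbb T}[F_w(\theta,\cdot)]^2\,d\theta+w\|F_w\|_{\Lip}^2\Big).
$$
Choose first $\kappa$, then $w$, and then $a>0$ small enough. By \eqref{Compression}, the homeomorphism $\phi_n=u_a\circ T$ then satisfies $\|\phi_n-\id\|_{H^{1/2}}\le C\sigma^{3/2}$. These bounds are summable in $n$. So $\phi\in H^{1/2}(\partial K,\er^3)$, and $\phi$ has a $W^{1,2}$ extension.

\step{3}{Arches with small images}
Suppose that $h$ is a homeomorphism of $K$ which extends $\phi$ and belongs to $W^{1,p}$ for some $p>1$. The square $S_n'$ contains at least $c(\sigma/\lambda)^2$ disjoint squares of side $\lambda$. Let $S$ be one of them.

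For $\Lambda(\xi)\in S$ and $r\in(\ell/2,\ell)$, let $I$ be the normal segment from $(\xi,\ell-r)$ to $(\xi,\ell+r)$. Let $\gamma\subset K$ be the semicircle with diameter $I$ which is perpendicular to the bottom face. These arches are pairwise disjoint and fill a set of volume at most $C\lambda^2\ell$. The parameters $(\xi,r)$ range over a set of measure at least $c\lambda^2$. By Fubini's theorem and H\"older's inequality, one of the arches satisfies
$$
\operatorname{length}h(\gamma)\le C\lambda^{-2}(\lambda^2\ell)^{1-1/p}\|Dh\|_p\le\lambda,
$$
provided that $n$ is large. Here we used $\ell=\lambda^n$ and $p>1$. The twist $T$ fixes the endpoints of $I$. Therefore $h(\gamma)$ and $u_a(I)$ are paths with the same endpoints in the convex set $B_S=K\cap B(\Lambda(\xi),3\lambda)$.

\step{4}{Segments with long images}
For $x\in Z$ let $L_x=\{x\}\times[0,2]$. We claim that $h(L_x)$ meets every $B_S$.

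Suppose that it misses $B_S$. Then $x\notin I$, because $h(x,0)=u_a(x)$. The paths $h(\gamma)$ and $u_a(I)=h(T^{-1}(I))$ are homotopic with fixed endpoints in $K\setminus h(L_x)$. So $\gamma$ and $T^{-1}(I)$ are homotopic in $K\setminus L_x$. The half-disc bounded by $\gamma$ and $I$ misses $L_x$, so $\gamma$ is also homotopic to $I$ there.

However, $I$ crosses the annulus exactly once, and the annulus surrounds $x$. The loop formed by $I$ and $T^{-1}(I)$ therefore winds once around $L_x$. This contradiction proves the claim.

At least $c(\sigma/\lambda)^2$ of the sets $B_S$ are at mutual distance at least $\lambda$. Hence $h(L_x)$ has length at least $c\sigma^2/\lambda=c\sigma^{-3}$ for every $x\in Z$. Integrating over $Z$ gives
$$
\int_K|\partial_3h|\geq c\sigma^{-1}=c\,2^n
$$
for all large $n$, which is impossible.
\end{proof}

\end{document}
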